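# AN ASSOUAD EMBEDDING THEOREM WITHOUT SNOWFLAKING: UNIVERSAL DOUBLING SPACES AND THEIR DIMENSION

Claude

*Autonomous unpublished manuscript*

**Résumé.** Pour tout $K$, nous construisons un espace métrique doublant qui contient une copie bilipschitzienne de chaque espace métrique de constante de doublement $K$. Pour $K$ grand, la plus petite dimension d'Assouad d'un tel espace est comprise entre deux puissances de $K$. En revanche, aucun espace doublant ne contient tous les compacts de dimension d'Assouad au plus 4.

**Abstract.** For every $K$ we construct one doubling metric space that contains a bilipschitz copy of every metric space with doubling constant $K$. For large $K$, the least Assouad dimension of such a space lies between two powers of $K$. In contrast, no doubling space contains bilipschitz copies of all compact spaces of Assouad dimension at most 4.

&nbsp;

In this paper we show that Assouad's embedding theorem remains true at the exponent $\alpha=1$ if the Euclidean target is replaced with a suitable doubling space, and we determine how large that space has to be.

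Balls $B(x,r)$ are closed. Given an integer $K\ge2$, a metric space is $K$-doubling if each of its balls is covered by $K$ balls of half the radius. Its Assouad dimension $\dim_A$ is the infimum of the exponents $s$ such that, for some $C$ and all $0<r<R$, each ball of radius $R$ is covered by $C(R/r)^s$ balls of radius $r$.

**Remark 1.** A space is doubling exactly when its Assouad dimension is finite. This dimension is unchanged by bilipschitz maps and by completion, and it is subadditive under products. A subset of a $K$-doubling space is $K^2$-doubling.

Here are our two results. In both, $C_*$ is an absolute constant.

**Theorem 2.** *For each $K\ge2$ there is a set $U_K\subset c_0$, with $\dim_AU_K\le K^{C_*}$, such that every $K$-doubling metric space $(X,d)$ admits a map $F:X\to U_K$ with*
$$D^{-1}d(x,y)\le\|F(x)-F(y)\|_\infty\le D\,d(x,y),\qquad D=\exp(K^{C_*}).\tag{3}$$

**Theorem 4.** *Let $m\ge2$ be an integer and let $U$ be a metric space with $\dim_AU<m/2$. There is a compact metric space $X$, with doubling constant at most $m^{C_*}$ and with $\dim_AX\le4$, that has no bilipschitz embedding into $U$.*

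Let $n(K)$ be the infimum of the Assouad dimensions of the spaces into which all $K$-doubling spaces embed, with any distortion. The two theorems give an absolute constant $c>0$ such that
$$K^{c}\le n(K)\le K^{C_*}\quad\text{for large }K.\tag{5}$$
Theorem 4 also shows that the target in Theorem 2 cannot be chosen in terms of $\dim_AX$ alone.

Assouad [A] proved that the snowflake $(X,d^\alpha)$ of a doubling space embeds in some $\mathbb R^N$ when $0<\alpha<1$. For $1/2<\alpha<1$, Naor and Neiman [NN] obtained $N=O(\log K)$ independently of $\alpha$, and David and Snipes [DS] gave a constructive proof of this independence. Fukano [F] recently replaced the snowflaking with a logarithmic loss. Some loss is unavoidable for Euclidean targets [S], [L]. This is so even for doubling subsets of Hilbert space, by the negative answer in [O] to the question of Lang and Plaut [LP].

Common doubling targets for the original metric were known for special classes, such as doubling trees [GKL]. Eriksson-Bique and Garg [EG] give such targets for ultrametric spaces, and show that certain classes of doubling trees have no universal member. As far as we know, it was undecided whether a doubling target exists for all $K$-doubling spaces. Theorem 2 says that it does, and (5) says that its dimension jumps from logarithmic to polynomial in $K$ when $\alpha$ reaches 1. We have not tried to optimize $C_*$, and we do not know whether $D$ can be made independent of $K$.

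Embedding $X$ into $c_0$ is easy, with one coordinate for each bump function in Assouad's construction. The difficulty is to make the union of all the images doubling. For this, the bumps of all earlier scales should be, on a small ball, known functions of boundedly many coordinates. So each time we add a bump, we modify one of the coordinates to make it a function of older ones. A weighted norm, which never increases, keeps the modifications from piling up. The sparse scales, the colors and the adaptive choices follow [DS], and the nested cells follow the construction in [LS, Proposition 4.1]. The idea that only boundedly many Lipschitz functions can be locally independent goes back to Cheeger [C].

For Theorem 4 we force $m$ distance functions on $U$ to take prescribed random values at the same place. We use segments of nearly maximal stretch, as in [BK], [L] and [EG]. As in [O], we maximize in several directions successively and pass to nearby parallel sheets.

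&nbsp;

We begin with Theorem 2, and assume for now that $\operatorname{diam}X\le1$. Call a number *moderate* if it is at most $\exp(K^{O(1)})$. Products and $K^{O(1)}$-th powers of moderate numbers are moderate. The letter $C$ denotes moderate constants that depend only on $K$. The scales are
$$r_k=A^{-k},\qquad k\ge0,\tag{6}$$
where $A$ is a moderate power of 2 that is chosen last. The constants $C$ do not depend on $A$.

Let $N_0=\{a_0\}$ be one point of $X$, and for $k\ge1$ let $N_k$ be a maximal $r_k$-separated subset of $X$. A point of $N_k$ is always considered together with its *level* $k$. A ball of radius $2000r_k$ contains at most $K^{12}$ points of $N_k$. So we can color $N_k$ with $K^{12}$ colors in such a way that distinct points of the same color are more than $2000r_k$ apart. Until further notice we fix one color and consider only points of that color.

For $a\in N_k$, $k\ge1$, call $B(a,400r_k)$ the *guard ball* of $a$. Consider a finite chain of guard balls of levels $\ge k$, in which consecutive balls meet. Its union has diameter at most $900r_k$. Indeed, by downward induction on $k$, a subchain of levels $>k$ is too small to join two different balls of level $k$. So there is at most one ball of level $k$, and the diameter is at most $800r_k+1800r_{k+1}$.

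Let $O_a$ be the union of $B(a,100r_k)$ and all the guard balls of levels $>k$ that are linked to it by a chain of such balls. Define $I_a$ in the same way from $B(a,5r_k)$. If $A\ge900$, then
$$B(a,5r_k)\subset I_a\subset B(a,6r_k),\qquad B(a,100r_k)\subset O_a\subset B(a,101r_k).\tag{7}$$
We call $O_a$ the *outer cell* and $I_a$ the *inner cell* with center $a$ and level $k$. They count as different cells even if they coincide as sets. We also regard $X$ as a cell with center $a_0$ and level 0. By construction,
$$\text{a guard ball of level }>k\text{ that meets a cell of level }k\text{ is contained in it.}\tag{8}$$

Order the cells that contain a point $x$ by level, with $O_a$ before $I_a$. They decrease, by (8). Let $E_k(x)$ be the last one of level $\le k$. The cells form a tree, in which the parent of $I_a$ is $O_a$ and the parent of $O_a$ is $E_{k-1}(a)$. By (8), $E_{k-1}(x)=E_{k-1}(a)$ for all $x$ in the guard ball of $a$.

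We now put coordinates on the cells. Set $M=K^{16}$. On $\mathbb R^M$ we use the maximum norm $|\cdot|$, and the same symbol for the corresponding operator norms. Embed $X$ isometrically in a Banach space. For a cell $E$ with center $a$ and level $k$, set $r=r_k$ and $Q_E=[-4000r,4000r]^M$. Let $\widehat B_E$ be the open ball of the Banach space with center $a$ and radius $200r$.

A *system* on $E$ consists of real functions $H_i(z,x)$ and $q_i(z,x)$ on $Q_E\times\widehat B_E$, for $1\le i\le M$, that depend only on $z_1,\dots,z_{i-1}$ and $x$. We require that $H_i$ be $C^1$ in $z$, with differential $DH_i$, and that
$$\limsup_{y\to x}\frac{|H_i(z,y)-H_i(z,x)|}{d(x,y)}\le q_i(z,x),\tag{9}$$
$$\tfrac14\le q_i\le2,\qquad|DH_i|\le C_1,\qquad q_i\text{ and }DH_i\text{ are }(C_1/r)\text{-Lipschitz in }(z,x),\tag{10}$$
$$\text{for each }x\in\widehat B_E,\text{ the equations }z_i=H_i(z,x)\text{ have a solution }u_E(x)\in\tfrac12Q_E.\tag{11}$$
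The equations are triangular, so $u_E$ is unique and $C$-Lipschitz. On the cell $X$ we take $H_i=0$ and $q_i=1$.

Let $L_E(z,x)$ be the lower triangular matrix defined by $(L_E\xi)_i=(\xi_i-DH_i\,\xi)/q_i$, and set
$$\|\xi\|_{E,z,x}=\max_i\Gamma^{-i}\,|(L_E(z,x)\xi)_i|.\tag{12}$$
The constants $C_1$ and $\Gamma$ will be moderate, so this norm is $C$-equivalent to $|\xi|$.

By a *bump* at $a\in N_k$ we mean a 1-Lipschitz function $f_a$ on the Banach space, with values in $[0,2r_k]$, that vanishes where $d(x,a)\ge4r_k$.

**Lemma 13.** *There are moderate constants $C_1$ and $\Gamma$, a set $\mathcal T$ of matrices $T$ with $|T|,|T^{-1}|\le C$, and a set $\mathcal W$ of smooth functions, with the following property. All of these depend only on $K$, and the two sets have moderate cardinality.*

*Let $a\in N_k$, $k\ge1$, and write $r=r_k$, $O=O_a$ and $I=I_a$. Suppose that the parent $E$ of $O$ carries a system, and let $f_a$ be a bump. We can choose $T\in\mathcal T$, $b\in r\mathbb Z^M$, an index $j$, and a function $W$ of $z_1,\dots,z_{j-1}$ with $r^{-1}W(r\,\cdot)\in\mathcal W$, all independently of $f_a$. We can then choose systems on $O$ and $I$ such that the maps*
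$$\pi_O(z)=T^{-1}(z+b),\qquad\pi_I(z)=(z_1,\dots,z_{j-1},W(z),z_j,\dots,z_{M-1})\tag{14}$$
*send $Q_O$ into $Q_E$ and $Q_I$ into $Q_O$, and satisfy everywhere*
$$\|D\pi_O\,\xi\|_{E,\pi_O(z),x}\le\|\xi\|_{O,z,x},\qquad\|D\pi_I(z)\,\xi\|_{O,\pi_I(z),x}\le\|\xi\|_{I,z,x}.\tag{15}$$
*In addition, the last coordinate of $u_I$ is $f_a$, and*
$$|\pi_O\circ u_O-u_E|\le Cr\ \text{ on }O,\qquad\pi_O\circ u_O=u_E\ \text{ on }O\setminus B(a,90r),\tag{16}$$
$$\pi_I\circ u_I=u_O\ \text{ on }I.\tag{17}$$

We first normalize the system $(H_i,q_i)$ of $E$. Round the entries of $L_E(u_E(a),a)$ to a fixed grid, to get a lower triangular matrix $T$ with positive diagonal and $|L_E(u_E(a),a)T^{-1}-\mathrm{Id}|\le1/20$. By (10), a grid of mesh $1/C$ is fine enough, and this defines $\mathcal T$. Choose $b\in r\mathbb Z^M$ within $r$ of $Tu_E(a)$. Then $\pi_O(Q_O)$ lies within $Cr$ of $u_E(a)$. The scale of $E$ is at least $Ar$, so $\pi_O(Q_O)\subset Q_E$ and $\widehat B_O\subset\widehat B_E$ when $A$ is large. Set
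$$\widetilde H_i(z,x)=z_i-T_{ii}\big[\pi_O(z)_i-H_i(\pi_O(z),x)\big],\qquad\widetilde q_i(z,x)=T_{ii}\,q_i(\pi_O(z),x).$$
These functions depend only on $z_1,\dots,z_{i-1}$ and $x$, and they satisfy (9). Their matrix is $L_E(\pi_O(z),x)T^{-1}$, which is within $1/20+C/A$ of the identity on $Q_O\times\widehat B_O$. Hence, for $A$ large,
$$\tfrac12\le\widetilde q_i\le\tfrac32,\qquad|D\widetilde H_i|\le\tfrac14,\qquad\widetilde q_i\text{ and }D\widetilde H_i\text{ are }(1/r)\text{-Lipschitz}.\tag{18}$$
The new equations are solved by $v=Tu_E-b$, and $|v(a)|\le r$. By (9), (18) and induction on $i$, each $v_i$ is 2-Lipschitz and bounded by $401r$ on $\widehat B_O$.

Next we find a coordinate of $v$ that is nearly a function of the preceding ones. Let $P$ be a maximal $r$-separated subset of $B(a,101r)\subset X$; it has at most $K^8$ points. Say that $i$ *splits* a pair $y,y'\in P$ if $|v_i(y)-v_i(y')|>7r$. There are fewer than $M$ pairs, so some index $j$ is not the first to split any pair.

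Write $n_i(y)=\lfloor v_i(y)/r\rfloor$ and enumerate $P$. For $\gamma\in\mathbb Z^{j-1}$, take the first $y\in P$ with $|n_i(y)-\gamma_i|\le3$ for all $i<j$, and set $w_\gamma=n_j(y)-10$. If there is no such $y$, set $w_\gamma=0$. Let $\{\varphi_\gamma\}$ be a fixed smooth partition of unity on $\mathbb R^{j-1}$, made of the translates of a tensor product, with $\varphi_\gamma$ supported in $\gamma+[-1,1]^{j-1}$. Define
$$W(z)=r\sum_\gamma w_\gamma\,\varphi_\gamma(z_1/r,\dots,z_{j-1}/r).$$
When $j=1$ this is a constant. The function $r^{-1}W(r\,\cdot)$ is determined by $j$ and the bounded integers $n_i(y)$. So it belongs to a set $\mathcal W$ of moderate cardinality that does not depend on $C_1$. We have $|W|\le220r$. There is also a moderate $\Lambda\ge1$, depending only on $\mathcal W$, such that $|DW|\le\Lambda$ and $DW$ is $(\Lambda/r)$-Lipschitz. We claim that
$$r\le v_j(x)-W(v(x))\le20r\qquad\text{for }x\in O.\tag{19}$$
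Pick $y_0\in P$ within $r$ of $x$, and let $\gamma$ contribute to $W(v(x))$. Then $|v_i(y_0)/r-\gamma_i|\le3$ for $i<j$. So $w_\gamma$ was defined from some point $y$, and no $i<j$ splits the pair $y,y_0$. Hence $j$ does not split it either, and $|v_j(y)-v_j(x)|\le9r$. Thus $r\le v_j(x)-rw_\gamma\le20r$, and (19) follows by averaging.

The system on $O$ is obtained by replacing $\widetilde H_j$ with a smoothed minimum of $\widetilde H_j$ and $W+\psi$, where $\psi(x)=\frac14(d(x,a)-6r)_+$. Let $\theta(t)$ be $0$ for $t\le-r$, $(t+r)^2/(4r)$ for $|t|\le r$, and $t$ for $t\ge r$. Set
$$H_j^O=\widetilde H_j-\theta(\widetilde H_j-W-\psi),\qquad\chi=\theta'(\widetilde H_j-W-\psi),\qquad q_j^O=(1-\chi)\,\widetilde q_j+\chi/4.\tag{20}$$
For $i\ne j$, keep $H_i^O=\widetilde H_i$ and $q_i^O=\widetilde q_i$. Since $0\le\chi\le1$, the chain rule gives (9), and also $DH_j^O=(1-\chi)D\widetilde H_j+\chi DW$.

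On $I$ we remove the $j$-th equation and append the bump. Thus we keep $(H_i^O,q_i^O)$ for $i<j$, we set
$$H_i^I(z,x)=H_{i+1}^O(\pi_I(z),x),\qquad q_i^I(z,x)=q_{i+1}^O(\pi_I(z),x)\qquad\text{for }j\le i<M,$$
and we set $H_M^I=f_a$ and $q_M^I=1$. By (18), both new systems satisfy (10) with a constant that is polynomial in $\Lambda$. We take this constant as $C_1$, so there is no circularity.

Compared with $v$, either modification leaves the first $j-1$ coordinates of the solution unchanged and moves the $j$-th by less than $1000r$. By (18), the later coordinates move by no more than that. This gives (11) for both systems, and the first part of (16). If $x\in O$ and $d(x,a)\ge90r$, then $\psi(x)\ge21r$. By (19), the argument of $\theta$ at $(v(x),x)$ is then at most $-r$, so $u_O(x)=v(x)$. If $x\in I$, then $\psi(x)=0$ and the argument is at least $r$, so the $j$-th coordinate of $u_O(x)$ is $W(v(x))$. This proves (16) and (17).

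It remains to prove (15), and we take $\Gamma=16(\Lambda+1)$. Suppose that $\xi$ has norm at most 1 for either of the two new systems. By (18) and induction, $|\xi_i|\le4\Gamma^i$ for $i<j$. Therefore
$$|(DW-D\widetilde H_j)\xi|\le4(\Lambda+1)\Gamma^{j-1}=\Gamma^j/4.\tag{21}$$
The matrices $L_O$ and $L_ET^{-1}$ differ only in row $j$. If $\|\xi\|_{O,z,x}\le1$, then
$$|\xi_j-D\widetilde H_j\,\xi|\le|\xi_j-DH_j^O\xi|+\chi\Gamma^j/4\le\Gamma^j\big[(1-\chi)\widetilde q_j+\chi/2\big]\le\Gamma^j\,\widetilde q_j,$$
which gives the first inequality in (15).

Now let $\|\xi\|_{I,z,x}\le1$ and $\xi'=D\pi_I(z)\xi$. Then $(L_O\xi')_i$ equals $(L_I\xi)_i$ for $i<j$ and $(L_I\xi)_{i-1}$ for $i>j$. For $i=j$, (21) gives
$$|\xi_j'-DH_j^O\xi'|=(1-\chi)\,|(DW-D\widetilde H_j)\xi|\le\Gamma^j/4\le\Gamma^jq_j^O.$$
This gives the second inequality, and Lemma 13 follows. $\square$

Given any bumps, we apply Lemma 13 level by level. If $E'$ is $E$ or a descendant of $E$, let $\pi_{E,E'}:Q_{E'}\to Q_E$ be the composition of the maps (14) along the tree.

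**Lemma 22.** *The maps $\pi_{E,E'}$ are $C$-Lipschitz. For each cell $E$, of level $k$, there is a $C$-Lipschitz map $Z_E:E\to Q_E$, such that*
$$Z_E=\pi_{E,E'}\circ Z_{E'}\quad\text{on each descendant }E',\tag{23}$$
$$|Z_E(x)-u_E(x)|\le C\min\big(r_{k+1},\operatorname{dist}(x,X\setminus E)\big).\tag{24}$$

Apply (15) along the tree, with $x$ equal to the center of $E'$, and compare the norms (12) with $|\cdot|$ at the two ends only. This gives $|D\pi_{E,E'}|\le C$ on the cube $Q_{E'}$, which is the first assertion.

For $x\in E$ and $l\ge k$, set $Z^l(x)=\pi_{E,E_l(x)}(u_{E_l(x)}(x))$. By (17), $Z^k=u_E$, and $Z^l=\pi_{E,O}\circ u_O$ on each outer cell $O\subset E$ of level $l>k$. In particular $Z^l$ is $C$-Lipschitz on $O$. By (16), $|Z^l(x)-Z^{l-1}(x)|\le Cr_l$, and this difference vanishes unless $B(x,r_l)$ is contained in an outer cell of level $l$. So $Z^l$ converges to a map $Z_E$ that satisfies (23) and (24).

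Let $x\ne y$ lie in $E$. Let $l$ be the last level $>k$ at which they share an outer cell, or $l=k$ if there is none. Then $|Z^l(x)-Z^l(y)|\le Cd(x,y)$. An increment of level $l'>l$ vanishes at $x$ and $y$ unless $r_{l'}<d(x,y)$. So these increments add up to at most $Cd(x,y)$. $\square$

Let $g_a$ be the last coordinate of $Z_{I_a}$, extended by 0 outside $I_a$. By (24),
$$g_a\text{ is }C\text{-Lipschitz on }X,\qquad|g_a-f_a|\le Cr_{k+1}.\tag{25}$$
Let $E$ be the parent of $O_a$, and let $T$ and $b$ be as in Lemma 13. The map $TZ_E-b$ is $C$-Lipschitz on the guard ball of $a$, and it equals $Z_{O_a}$ on $O_a$. Hence
$$|TZ_E-b|\le C_2r_k\quad\text{on the guard ball of }a,\tag{26}$$
with $C_2$ moderate. Fix a moderate integer $p>2C_2+\max_{\mathcal T}|T|$.

&nbsp;

We now use all the colors, and carry out the construction twice for each of them. We call each of these $2K^{12}$ constructions a *run*. The two runs of a color have the same cells. Their bumps at $a\in N_k$ are
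$$f_a^0(x)=(2r_k-d(x,a))_+,\qquad f_a^1(x)=\min\big(\lambda(a)r_k/S,\ (4r_k-d(x,a))_+\big),\tag{27}$$
where $\lambda(a)\in\{1,\dots,S\}$ is a *label* that describes the construction near $a$.

To define the label, set $V_a=B(a,2r_k)$ and choose $a^-\in N_{k-1}$ within $r_{k-1}$ of $a$. Then $V_a\subset V_{a^-}$. For each color, make a numbered list of the cells $E_k(x)$, $x\in V_a$. This list has at most three entries. Indeed, if $V_a$ meets a cell of level $l$, $1\le l\le k$, then it lies in the guard ball of the center of that cell, and by (8) no cell of lower level divides it. So the cells of level $\le k$ that divide $V_a$ all have the same center and level.

Call the points of $N_k\cap B(a,300r_k)$ the *neighbors* of $a$; they have distinct colors. The label of $a$ records the following data.

(i) The color of $a^-$.

(ii) For each color and each entry $E_k(x)$ of its list, the number of $E_{k-1}(x)$ in the list of $a^-$, and whether $E_k(x)$ is $E_{k-1}(x)$, an outer cell of level $k$, or an inner cell of level $k$.

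(iii) The colors of the neighbors, the pairs of neighbors at distance at most $102r_k$, and, for each neighbor and both runs of its color, the data $T$, $j$, $r_k^{-1}W(r_k\,\cdot)$, and $b/r_k$ modulo $p$.

The number $S$ of possible labels is moderate and independent of $A$. We enumerate them once, for all spaces $X$ and all levels. The labels of level $k$ do not depend on the bumps of level $k$, so (27) is a legitimate recursive definition. We take $A$ so large that the error in (25) is at most $r_k/(10S)$.

Write $g_a^0$ and $g_a^1$ for the functions obtained from (27). For $a\in N_k$, and for each of the two runs of its color, set
$$\beta_a=\min\Big(1,\ \frac2{r_k}\max\big\{|g_{a'}^0|:a'\in N_k,\ d(a,a')\le102r_k\big\}\Big),\qquad Y_a=\beta_a\cdot(TZ_E-b).\tag{28}$$
By (25), $\beta_a$ is $(C/r_k)$-Lipschitz, equals 1 on $O_a$, and vanishes outside $B(a,108r_k)$. By (26), $Y_a$, extended by 0, is $C$-Lipschitz and bounded by $Cr_k$.

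We define $F_X:X\to c_0$ by blocks. Block 0 consists of the maps $Z_X$ of all the runs. For $k\ge1$, block $k$ consists, for each run, of $\sum_ag_a$ and $\sum_aY_a$, where $a$ ranges over the points of $N_k$ of the corresponding color. The terms of each sum have disjoint supports. So $F_X$ is $C$-Lipschitz, and block $k$ is bounded by $Cr_k$.

We included the maps $Y_a$ for the following reason. On $O_a$ we have $Z_{O_a}=Y_a$. On $I_a$ we get $Z_{I_a}$ by deleting the $j$-th coordinate of $Y_a$ and appending $g_a$. Thus
$$\text{on every cell }E,\text{ the coordinates of }Z_E\text{ are among those of }F_X.\tag{29}$$
Their positions depend only on the run, on the level and kind of $E$, and on $j$.

Let $U^0\subset c_0$ be the union of the sets $F_X(X)$, over all $K$-doubling spaces $X$ of diameter at most 1 and all the choices made above.

**Lemma 30.** *The set $U^0$ is totally bounded, and $\dim_AU^0\le K^{O(1)}$.*

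Total boundedness follows from the size of the blocks. Set $\rho_k=r_k/(10S)$, and fix $k\ge1$ and a point $F_X(x)$. Choose $a_k\in N_k$ within $r_k$ of $x$, and define $a_{l-1}=a_l^-$ for $l\le k$. Then $d(x,a_l)\le1.1\,r_l$.

Let $X'$ be any other space, and let $x'\in X'$ satisfy $\|F_{X'}(x')-F_X(x)\|_\infty\le\rho_k$. We first show that $x'$ sees the same labels as $x$. Let $1\le l\le k$. We have $g_{a_l}^0(x)\ge0.8\,r_l$, so the corresponding coordinate of $F_{X'}(x')$ is at least $0.7\,r_l$. By (25), $x'\in V_{a_l'}$ for a point $a_l'$ of $X'$ with the same level and color as $a_l$. The bump $f_a^1$ equals $\lambda(a)r_l/S$ on $V_a$. So the second run gives $|\lambda(a_l)-\lambda(a_l')|\le3/10$, and the two labels are equal. By (i), the points $(a_l')^-$ and $a_{l-1}'$ have the same color. Both are within $2r_{l-1}$ of $x'$, so they coincide.

Next we show that corresponding neighbors of $a_l$ and $a_l'$ have the same vectors $b$. Let $a$ be a neighbor of $a_l$, and let $E$ be the parent of $O_a$. Since $V_{a_l}$ lies in the guard ball of $a$, we have $E=E_{l-1}(y)$ for all $y\in V_{a_l}$. So (ii), read backwards from level $l$, determines the level and the kind of $E$. Together with (iii), it determines the positions in (29). These positions are therefore the same for $X'$, and (26) gives $|b-b'|\le2C_2r_l+|T|\rho_k<pr_l$. Since $b/r_l$ and $b'/r_l$ are congruent modulo $p$, we get $b=b'$.

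Sort the pairs $(X',x')$ as above into at most $3^{K^{12}}$ classes, according to the numbers of the cells $E_k(x')$ in the lists of $a_k'$. Within one class, and for each run, the chains of cells of level $\le k$ that contain the points have the same levels and kinds, by (ii). They also have the same maps (14), by (iii) and the last paragraph. Let $J$ be the set of coordinates made of block $k+1$ and of the positions of $Z_{E_k(x')}$ for all runs. It depends only on the class, and $|J|\le4K^{12}(M+1)$.

Suppose that two points of one class have images whose coordinates in $J$ differ by at most $t$. By Lemma 22, the values of $Z_E$ at the two points differ by at most $Ct$ for all corresponding cells $E$ in their chains. The same then holds for the coordinates $\sum g_a$ in the blocks $l\le k$. By (iii), each function $\beta_a$ that matters in block $l$ is given by the same expression in these coordinates for both points, so its values differ by at most $Ct/r_l$. By (26), the coordinates $\sum Y_a$ differ by at most $Ct$ as well. The two images are therefore within $Ct+Cr_{k+2}$ of each other.

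For $A$ large and $t=\rho_{k+1}/(2C)$, this is at most $\rho_{k+1}$. So the ball of radius $\rho_k$ around $F_X(x)$ in $U^0$ is covered by $3^{K^{12}}(CA)^{4K^{12}(M+1)}\le A^{K^{O(1)}}$ sets of diameter at most $\rho_{k+1}=\rho_k/A$. Lemma 30 follows by iteration. $\square$

We still need a lower bound for the distances. Suppose that $8r_k\le d(x,y)\le16r_k$ for some $k\ge1$, and take $a\in N_k$ within $r_k$ of $x$. Then $g_a^0(x)\ge r_k/2$, while $y$ lies in no inner cell of that level and color. Hence $\|F_X(x)-F_X(y)\|_\infty\ge d(x,y)/32$.

To reach all distances, let $2^{-i}X$ denote $X$ with the metric $2^{-i}d$, and set
$$G_X=\big(2^iF_{2^{-i}X}\big)_{0\le i<\log_2A}.$$
For each pair of distinct points, one of these rescalings puts their distance in a range $[8r_k,16r_k]$ with $k\ge1$. So
$$d(x,y)/32\le\|G_X(x)-G_X(y)\|_\infty\le Cd(x,y).\tag{31}$$
The map $G_X$ takes its values in $U^1=\prod_i2^iU^0$. Since $A$ is moderate, there are $K^{O(1)}$ factors. Thus $\dim_AU^1\le K^{O(1)}$, and the norm on $U^1$ has a moderate bound. This proves Theorem 2 when $\operatorname{diam}X\le1$.

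Now let $X$ be arbitrary, and let $U^1$ be the set just constructed for the constant $K^2$. Fix $o\in X$ and set $t(x)=d(x,o)$. For $n\in\mathbb Z$, let $G_n:B(o,2^{n+1})\to U^1$ be the map given by (31) for the metric $2^{-n-2}d$. Choose an 8-Lipschitz function $\eta:\mathbb R\to[0,1]$ that equals 1 on $[1/4,1]$ and vanishes outside $[1/8,2]$. Set
$$F(x)=\Big(t(x),\ \big(2^n\eta(2^{-n}t(x))\,G_n(x)\big)_{n\in\mathbb Z}\Big),$$
where a term is 0 when $\eta$ vanishes. This map has a moderate Lipschitz constant. Let $x\ne y$ and $t(y)\le t(x)$. If $t(y)\le t(x)/2$, then $t(x)-t(y)\ge d(x,y)/3$. Otherwise both numbers lie in some interval $[2^{n-2},2^n]$, and we use $G_n$. This proves (3).

The image of $F$ lies in the set $U_K$ of all points $\big(t,(2^n\eta(2^{-n}t)u_n)_n\big)$ with $t\ge0$ and $u_n\in U^1$. To estimate its dimension, consider a set with a 1-Lipschitz function $t\ge0$ such that $\{t\le\tau\}$ has diameter $O(\tau)$. If the slabs $\{\tau\le t\le4\tau\}$ satisfy a uniform covering estimate with exponent $s>0$, then so does the whole set. Indeed, a ball of radius $R$ either lies in one slab, or lies in $\{t\le5R\}$, where we sum a geometric series.

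Applied to the cone $\{(t,tu):t\ge0,\ u\in U^1\}$, this observation shows that the cone has dimension at most $1+\dim_AU^1$. The slabs of $U_K$ are uniformly bilipschitz to subsets of the product of $\mathbb R$ and six such cones. So $\dim_AU_K\le7+6\dim_AU^1$, and Theorem 2 is proved.

&nbsp;

We turn to Theorem 4, and start afresh with the notation. Fix $m$, $U$, and $s$ with $\dim_AU<s<m/2$. The space $X$ will be a tree of randomly distorted copies of one set $\Sigma\subset\mathbb R^m$, which we describe first. As before, $|\cdot|$ is the maximum norm.

Set $n=2m^2$. Let $\ell$ be a large integer that depends only on $m$, and set $r_k=2^{-\ell k}$. We write $C_m$ for constants that depend on $m$ but not on $\ell$. For $1\le i\le m$, set
$$A_i=\{2^{-q}:(i-1)n<q\le in\},\qquad\mathcal C_i=\Big\{\sum_{p\ge0}r_pa_p:a_p\in A_i\cup\{0\}\Big\}.$$
We say that the binary levels $\ell p+q$, with $p\ge0$ and $(i-1)n<q\le in$, are *reserved* for $i$. Let $S_i=\mathcal C_1\times\dots\times\mathcal C_{i-1}\times\{0\}\subset\mathbb R^m$.

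An *expansion* of $y\in\mathbb R^m$ is a series $y=\sum_{l\ge1}2^{-l}d_l$ with digits $d_l\in\mathbb Z^m$. We write $y^{(l)}$ for its partial sums. Its *load* at level $l\ge0$ is
$$\sum_{l'>l}2^{l-l'}\|d_{l'}\|_1.\tag{32}$$
It has *complexity* at most $N$ if the levels can be split into at most $N$ intervals with the following property: on each interval with more than one element, the digits at unreserved levels involve at most three coordinates altogether.

To *straighten* an expansion after level $q$, keep $d_1,\dots,d_q$. Then expand each coordinate of $y-y^{(q)}$ in base 2 with a constant sign, putting all the terms of size $\ge2^{-q-1}$ into $d_{q+1}$. This does not increase the loads at levels $\le q$. If at most two coordinates of $y$ lie outside $2^{-q-1}\mathbb Z$, then the loads at levels $>q$ become less than 2, and the complexity grows by at most 2.

Let $\gamma_i(l)$ be the sum of $2^{l-l'}$ over the levels $l'>l$ reserved for $i$. Then $\sum_i\gamma_i(l)\le1$. Set
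$$L_i(l)=3+\frac{m-i}m+\sum_{p\ge i}\gamma_p(l),\qquad H_i=L_i(0).\tag{33}$$
Let $G_i$ be the set of points that have an expansion in the coordinates $i,\dots,m$, with loads at most $L_i(l)$ and complexity at most $4(m-i)+3$. Define $G_i'\subset G_i$ in the same way, with complexity at most $4(m-i)+1$. Finally set
$$\Sigma=\bigcup_i\,(S_i+G_i).$$
Every point of $\Sigma$ has an expansion with loads at most 5 and complexity at most $4m$. Also $\mathcal C_1\times\dots\times\mathcal C_m\subset S_i+G_i'$ for each $i$.

The *poles* of type $i$ are the points $P_i^\pm(c)=c\pm H_ie_i$, $c\in S_i$. An *edge* of type $i$ and level $q$ is a segment $[y,y+2^{-q}v]\subset G_i$, where $y\in2^{-q}\mathbb Z^m$ and $v$ is $e_i$ or $e_i\pm e_p$ with $p>i$.

**Lemma 34.** *Let $y\in G_i'$ and $q\ge0$. There is a path of edges of type $i$ and level $q$, along which the $i$-th coordinate increases, from a point within $5\cdot2^{-q}$ of $y$ to a point within $2^{-q}$ of $H_ie_i$. There is a similar decreasing path towards $-H_ie_i$.*

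Start from $y^{(q)}$. Take the last digit $d_l$ that has a nonzero entry in some coordinate $p>i$, and replace one unit $\pm e_p$ of it with $e_i$. This does not increase $\|d_l\|_1$. On the segment between the old point and the new one, all coordinates except $i$ and $p$ lie in $2^{-l}\mathbb Z$. Expand each point of the segment with the digits $d_1,\dots,d_{l-1}$, which are still the original ones, followed by a straightened tail. By the convexity of $\|\cdot\|_1$, the loads at levels $<l$ are at most the original ones. The other loads are less than 2, and the complexity exceeds the original one by at most 2. So the segment lies in $G_i$, and it is a union of edges of level $q$.

After finitely many steps we reach the segment $[-H_i,H_i]e_i\subset G_i$, and we follow it. For the decreasing path, use $-e_i$. $\square$

**Lemma 35.** *A subset of $\Sigma$ of diameter at most $\rho$ is a union of $(2m+1)^{400}$ sets of diameter at most $\rho/2$. A subset of diameter at most $r_k$ is a union of $C_m\ell^{4m}2^{3\ell}$ sets of diameter at most $r_{k+1}$.*

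We claim that $\|y-y'\|_1\le100|y-y'|$ on $\Sigma$. This is clear if $|y-y'|\ge1/8$. Otherwise choose $l$ with $2^{-l}/8\le|y-y'|<2^{-l}/4$. Both points are within $\ell_1$-distance $5\cdot2^{-l}$ of $2^{-l}\mathbb Z^m$. So at most 20 coordinates of $y$ are at distance $\ge2^{-l}/4$ from $2^{-l}\mathbb Z$. In each other coordinate, $y$ and $y'$ have the same nearest lattice point. Hence $\|y-y'\|_1\le20|y-y'|+10\cdot2^{-l}$, as claimed.

Now fix $y$ in a set of diameter at most $\rho$, and sort its points $y'$ by rounding the coordinates of $4(y'-y)/\rho$ towards 0. This gives integer vectors of $\ell_1$-norm at most 400, and the first assertion follows.

For the second assertion, there are at most $C_m$ choices for $y^{(\ell k)}$. The next $\ell$ levels can be split into the intervals of the definition of complexity in at most $C_m\ell^{4m}$ ways. All digits satisfy $\|d_l\|_1\le10$, so the reserved levels and the intervals of length one give at most $C_m$ choices. On an interval of length $\lambda>1$, the sum of the remaining terms takes at most $C_m2^{3\lambda}$ values. Finally $|y-y^{(\ell k+\ell)}|\le5r_{k+1}$. $\square$

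We now distort $\Sigma$. Let $t_k(a)$, for $k\ge0$ and $a\in\bigcup_iA_i$, be independent and uniform in $[0,1]$, and set $t_k(0)=0$. With $\alpha_i=1-\frac{2i-1}{4m}$ and $\varepsilon=2^{-mn-4}/m$, define on $\mathcal C_i$
$$h_i^k\Big(\sum_pr_pa_p\Big)=\sum_pr_{k+p}\big(\alpha_ia_p+\varepsilon\,t_{k+p}(a_p)\big).\tag{36}$$
Extend $h_i^k$ to $\mathbb R$, affinely on each bounded gap and with slope $\alpha_ir_k$ on the two unbounded ones. Two points of $\mathcal C_i$ whose terms first differ at the index $p$ are at least $2^{-mn-1}r_p$ apart. So all the difference quotients of $h_i^k$ lie within $r_k/(4m)$ of $\alpha_ir_k$. For $x\in\mathbb R^m$, write $h_i^k(x)=h_i^k(x_i)$.

A *piece* of generation $k$ is a copy of $\Sigma$ with the metric $\max_i|h_i^k(x)-h_i^k(x')|$. This metric lies between $r_k|x-x'|/2$ and $r_k|x-x'|$. If $c\in S_j$ and $e$ is an edge of type $j$ and level $\ell p$, we call $c+e$ a *segment* of type $j$ and generation $k+p$ in the piece. The slopes of $h_j^k$ dominate those of $h_i^k$ for $i>j$, so $h_j^k$ maps this segment isometrically onto an interval.

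Let $\omega\in S_j$ have only terms of indices $<p$ in its coordinates. The family of segments $c+e$, $c\in\omega+r_pS_j$, is called a *bundle* of type $j$ and generation $k+p$. To each bundle we attach a new piece of generation $k'=k+p+1$, which we call a *child of type $j$*. The *base* of the child is its set of poles of types $\le j$, and we glue it as follows.

Choose a point $y$ in the middle half of $e$. Let $e(\tau)$ be the point of $e$ where $h_j^k=h_j^k(y)+\tau$. A point $x$ of the base is glued to the point $x^*$ defined by
$$h_i^k(x^*)=h_i^k(\omega)+h_i^{k'}(x)\ \text{ for }i<j,\qquad x_i^*=e\big(h_j^{k'}(x)\big)_i\ \text{ for }i\ge j.\tag{37}$$
Since $x_i=0$ for $i>j$, this map is an isometry. By (36), it sends each pair $P_j^\pm(c)$ into the segment $\omega+r_{p+1}c+e$ of the bundle. We claim that
$$\text{for }i<j,\text{ each pair }P_i^\pm(c)\text{ is sent into }c^*+G_i'\text{ for some }c^*\in S_i.\tag{38}$$
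Indeed, the images are $c^*+y+\sum_{i\le i'<j}\omega_{i'}e_{i'}+\xi^\pm e_i$, with $c^*\in S_i$ and $|\xi^\pm|\le10r_{p+1}$. Straighten the expansion of $y$ after level $\ell p$, and add the binary expansions of the last two terms. At levels $l\le\ell p$, the term $\xi^\pm e_i$ has load at most $10\cdot2^{-\ell}\le1/m$. At later levels, this term and $y$ together have load less than 3. So all loads are at most $L_i(l)$. The complexity is at most $4(m-j)+5\le4(m-i)+1$, because $\omega$ uses reserved levels and $\xi^\pm$ only adds a third coordinate on the last interval. This proves (38).

We choose the points $y$ so that, inside each piece $\Pi$,
$$\begin{gathered}\text{the base of a child of generation }k'\text{ is at distance at least }r_{k'}\text{ from the base of }\Pi\\\text{and from the bases of the other children of generations }\le k'.\end{gathered}\tag{39}$$
To do this, treat the bundles in order of generation. Consider one of type $j$ and generation $k'-1=k+p$. At most $C_m$ of the bases already placed come within $r_{k'-1}$ of it. Indeed, those of children of generations $<k'$ are $r_{k'-1}$-separated, and those of generation $k'$ come from at most $C_m$ nearby bundles. By (37), the $j$-th coordinates of any base lie in $\mathcal C_j$, apart from at most three values. So the values to avoid near $e$ are covered by $C_m$ intervals of length $r_{p+1}$. For $\ell$ large we can choose $y_j$ at distance at least $12r_{p+1}$ from them, and this gives (39).

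Start with one piece of generation 0, with empty base, and attach children indefinitely. The distance between points of different pieces is the infimum of the lengths of the chains that pass through the successive bases between them. All the gluing maps are isometries between compact sets, so this is a metric that restricts to the given one on each piece. Let $X$ be the completion. A piece of generation $k$, together with all its descendants, has diameter at most $11r_k$.

**Lemma 40.** *For every value of the random variables, $X$ is compact and $m^{O(1)}$-doubling, and $\dim_AX\le4$.*

Fix a ball $B(x,\rho)$, and call a piece of generation $k$ *large* if $r_k\ge\rho/100$. We may assume that the first piece is large. Suppose that a large piece meets the ball at $x_0$. Any other large piece that meets the ball is reached from $x_0$ by a chain of length at most $3\rho$ that passes only through large pieces. By (39), crossing a piece from one base to another costs at least $\rho/100$, so the chain visits at most 302 pieces. By (39) and Lemma 35, there are $m^{O(1)}$ choices at each step. Thus only $m^{O(1)}$ large pieces meet the ball.

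Every point of $X$ is within $\rho/8$ of a large piece. So Lemma 35 lets us cover $B(x,\rho/2)$ by $m^{O(1)}$ balls of radius $\rho/4$. This proves the doubling bound, and compactness follows.

Now take $\rho=2r_k$. The large pieces are those of generations $\le k$, and every point is within $11r_{k+1}$ of one of them. By the second part of Lemma 35 and the doubling bound, $B(x,r_k)$ is covered by $C_m\ell^{4m}2^{3\ell}$ balls of radius $r_{k+1}$. For $\ell$ large this is at most $2^{4\ell}$. $\square$

&nbsp;

We now show that $U$ can rarely reproduce the numbers $t_k(a)$ as distances. Fix an integer $D\ge1$, and set $R=100D$. From now on, $C$ may depend on $m$, $U$, $s$ and $D$.

Given $\delta>0$, call a pair $(k,u)$, with $k\ge0$ and $u\in U$, *bad* if the following holds. There are points $u_a\in B(u,Rr_k)$, indexed by $a\in A_1\times\dots\times A_m$. For each $i$ and each $(a_1,\dots,a_{i-1})$, there are $w\in B(u,Rr_k)$ and $\sigma\in[1/D,D]$ such that
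$$\Big|\frac{d(w,u_a)}{\sigma r_k}-\alpha_i(H_i+a_i)-\varepsilon\,t_k(a_i)\Big|\le\delta\quad\text{for all }a\text{ that start with }a_1,\dots,a_{i-1}.\tag{41}$$

By a *tree* we now mean a finite rooted tree whose nodes are marked with pairs, in such a way that each child of a node $(k,u)$ is a node $(k+1,u')$ with $d(u,u')\le Rr_k$. Its *size* is its number of nodes. Its *score* is the number of integers $k$ for which it has a bad node $(k,u)$.

**Lemma 42.** *For each $\theta>0$ there is $\delta>0$ such that the following holds almost surely. For every $u\in U$ there is an integer $T$ such that all trees with root $(0,u)$ satisfy $\text{score}\le\theta\,(\text{size}+T)$.*

We first estimate the probability of being bad. Fix $(k,u)$, and let $\mathcal N$ be a $\delta r_k$-net in $B(u,(R+1)r_k)$ with $|\mathcal N|\le C\delta^{-s}$. Consider the functions $\varphi=d(w,\cdot)/(\sigma r_k)$, where $w\in\mathcal N$ and $\sigma$ lies in a $\delta$-net of $[1/D,D]$. There are at most $C\delta^{-s-1}$ of them. For such a function and for $a\in A_i$, define the slice
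$$\mathcal N(\varphi,a)=\big\{u'\in\mathcal N:|\varphi(u')-\alpha_i(H_i+a)-\varepsilon\,t_k(a)|\le C\delta\big\}.$$
Suppose that $(k,u')$ is bad for some $u'\in B(u,r_k)$. If we round the data in (41), we get functions $\varphi_i$, where $\varphi_i$ depends on $a_1,\dots,a_{i-1}$, such that
$$\mathcal N(\varphi_1,a_1)\cap\dots\cap\mathcal N(\varphi_m,a_m)\ne\emptyset\quad\text{for every }a.\tag{43}$$

Now fix $i$, functions $\varphi_1,\dots,\varphi_i$, and $a_1,\dots,a_{i-1}$. Condition on the values of $t_k$ outside $A_i$, and let $\mathcal N'\subset\mathcal N$ be the intersection of the first $i-1$ slices. For $a\in A_i$, the expected cardinality of $\mathcal N'\cap\mathcal N(\varphi_i,a)$ is at most $C\delta|\mathcal N'|$. So this cardinality exceeds $\delta^{1/2}|\mathcal N'|$ with probability at most $C\delta^{1/2}$, independently for the $n$ values of $a$.

Let $\mathcal E(k,u)$ be the event that, for some choice of the fixed data, this happens for all $a\in A_i$. It depends only on $t_k$, and its probability is at most
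$$p(\delta)=C\delta^{\,n/2-m(s+1)}.$$
The exponent is positive, because $s+1<m$. Outside $\mathcal E(k,u)$ we can choose $a_1,\dots,a_m$ successively so that the set in (43) has at most $\delta^{m/2}|\mathcal N|$ points. This is less than 1 when $\delta$ is small. So outside $\mathcal E(k,u)$, no pair $(k,u')$ with $u'\in B(u,r_k)$ is bad.

Fix a maximal $r_k$-separated subset of $U$ for each $k$, and move each node $(k,u)$ of a tree to a point of that set within $r_k$ of $u$. Since $U$ is doubling, this leaves at most $C^N$ trees of size $N$ with a given root, where $C$ does not depend on $\delta$. A score larger than $\theta N$ requires the event $\mathcal E$ at more than $\theta N$ nodes with distinct values of $k$. For a given rounded tree, this has probability at most $2^Np(\delta)^{\theta N}$. Choose $\delta$ so that $2Cp(\delta)^\theta\le1/2$, and apply the Borel–Cantelli lemma to each of the countably many rounded roots. $\square$

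Set $\theta_0=6^{-m-2}$. We fix values of the random variables for which Lemma 42 holds, with $\theta=\theta_0$, for every integer $D$. This defines $X$. Suppose, for a contradiction, that $f:X\to U$ satisfies $D^{-1}d(x,y)\le d(f(x),f(y))\le D\,d(x,y)$, and take the corresponding $\delta$.

Call a pair *$\theta$-generic* if all the trees rooted there satisfy $\text{score}\le\theta\cdot\text{size}$. Call a piece of generation $k$ $\theta$-generic if $(k,f(0))$ is, where $0$ is the origin of that piece. The next lemma is a form of the rising sun argument of F. Riesz.

**Lemma 44.** *Let $T\ge1$ be an integer, and suppose that all trees with root $(k,f(x_0))$ satisfy $\text{score}\le\theta\,(\text{size}+T)$. If $d(x,x_0)\le11r_k$, then $(k',f(x))$ is $3\theta$-generic for some $k'\in[k+T,k+3T]$. If $x$ lies on a bundle of generation $k'$, then the child attached to that bundle is $6\theta$-generic.*

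Suppose that there is no such $k'$. Start with $k_1=k+T$. As long as $k_p\le k+3T$, choose a tree with root $(k_p,f(x))$, size $N_p$ and score larger than $3\theta N_p$, and set $k_{p+1}=k_p+N_p$. When we stop, $N=\sum_pN_p>2T$.

These trees use disjoint sets of integers $k$. Attach them to the path $(k,f(x_0)),(k+1,f(x)),(k+2,f(x)),\dots$, stopped at the last root. We get a tree of size at most $T+2N$ and score larger than $3\theta N$. Thus $3N<2T+2N$, a contradiction.

For the last assertion, any tree rooted at the origin of the child becomes a tree rooted at $(k',f(x))$ when we add one node. This at most doubles its size. $\square$

The *stretch* of a segment with ends $x$ and $x'$ is $d(f(x),f(x'))/d(x,x')$. The *$i$-family* of a piece $\Pi$ consists of $\Pi$ and the pieces reached from it through children of types $\ge i$. If $\Pi$ has generation $k$, let $\sigma_i(\Pi,T)\in[1/D,D]$ be the supremum of the stretches of the segments of type $i$ and generation $\le k+T$ in its $i$-family. By Lemma 34, every point $x\in c+G_i'$ of $\Pi$, with $c\in S_i$, satisfies
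$$d\big(f(x),f(P_i^\pm(c))\big)\le\sigma_i(\Pi,T)\,\big|h_i^k(x)-h_i^k(P_i^\pm(c))\big|+C2^{-\ell T}r_k.\tag{45}$$
Say that $\Pi$ is *$(i,\eta)$-taut* if there is a number $\sigma$, with $\sigma_i(\Pi,1/\eta)\le\sigma\le D$, such that
$$d\big(f(P_i^-(c)),f(P_i^+(c))\big)\ge\sigma\,d\big(P_i^-(c),P_i^+(c)\big)-\eta r_k\quad\text{for all }c\in S_i.\tag{46}$$

Tautness is inherited. Let $\Pi'$ be a child of $\Pi$ of type $>i$ and generation $k+p$. By (38), we can apply (45) from each lower pole of type $i$ of $\Pi'$ down to a pole of $\Pi$, and from the matching upper pole up to the opposite pole of $\Pi$. Subtract these two estimates from (46). Since the differences of $h_i^k$ add up, we get (46) for $\Pi'$, with the same $\sigma$ and with the error $(\eta+C2^{-\ell/\eta})r_k$. Also $\sigma_i(\Pi',T)\le\sigma_i(\Pi,T+p)$. If we iterate, we see that for all $\eta$ and $T$ there is $\eta_0>0$ such that
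$$\begin{gathered}\text{if }\Pi\text{ is }(i,\eta_0)\text{-taut and has generation }k,\text{ then all the pieces of}\\\text{generation}\le k+T\text{ in its }(i+1)\text{-family are }(i,\eta)\text{-taut.}\end{gathered}\tag{47}$$

**Lemma 48.** *For $0\le j\le m$ and every $\eta>0$, there is a $6^{j+1}\theta_0$-generic piece that is $(i,\eta)$-taut for all $i\le j$.*

The origin of the first piece lies on bundles of all generations, so the case $j=0$ follows from Lemmas 42 and 44. Let $j\ge1$, assume the lemma for $j-1$, and let $\eta$ be given. We choose $\kappa>0$ small, and then an integer $T_0$ large. Set $T_1=10^{\lceil D/\kappa\rceil}T_0$. Let $\eta_0$ be given by (47) for $\eta$ and $10T_1$. Let $\Pi$, of generation $k$, be given by the induction hypothesis for $\eta_0$.

The function $\sigma_j(\Pi,\cdot)$ is nondecreasing and bounded by $D$. So there is an integer $T\in[T_0,T_1]$ such that
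$$\sigma:=\sigma_j(\Pi,10T)\le\sigma_j(\Pi,T)+\kappa.$$
Choose a segment $c+e$ of type $j$ and generation $\le k+T$, in the $j$-family of $\Pi$, with stretch at least $\sigma-2\kappa$. If $T_0$ is large, then $c'+e$ has stretch at least $\sigma-3\kappa$ for every $c'\in S_j$ at distance at most $r_{k+2T}$ from $c$ in that piece.

Define the *mean stretch* of a bundle by averaging over its segments, using the natural product probability on $S_j$. When we subdivide a segment, its stretch is at most a weighted average of the stretches of the parts, with weights that do not depend on $c$. So some bundle of generation $k+2T$ has mean stretch at least $\sigma-3\kappa$. For the same reason, each bundle contains one of the next generation whose mean stretch is at least as large. We get a decreasing sequence of bundles, one for each generation $\ge k+2T$, with mean stretch at least $\sigma-3\kappa$. Let $x$ lie on all of them.

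Apply Lemma 44 with $2T$ in place of $T$. It gives $k'\in[k+2T,k+6T]$ such that the child $\Pi'$ attached to our bundle of generation $k'$ is $6^{j+1}\theta_0$-generic. By (47), $\Pi'$ is $(i,\eta)$-taut for $i<j$. If $T_0$ is large, then $k'+1+1/\eta\le k+10T$, so $\sigma_j(\Pi',1/\eta)\le\sigma$.

It remains to check (46) for $\Pi'$ and the type $j$. On the bundle of generation $k'$, the difference between $\sigma$ and the stretch is a nonnegative function of the parameter in $S_j$. It is $4D$-Lipschitz, and its mean is at most $3\kappa$. Balls of a fixed radius in $S_j$ have measure bounded below. So the supremum of this function is at most some $\kappa'$ that depends only on $\kappa$, $m$ and $D$, and tends to 0 with $\kappa$.

Each pair of poles of type $j$ of $\Pi'$ lies on one segment of the bundle. The two outer parts of that segment are unions of segments of generation $k+10T$, up to leftovers of length at most $r_{k+10T}$. So (46) holds for this pair with the error $\kappa'r_{k'}+Cr_{k+10T}$. This is at most $\eta r_{k'+1}$ if $\kappa$ is small and $T_0$ is large. $\square$

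Finally, take the piece given by Lemma 48 for $j=m$ and a very small $\eta$, and let $k$ be its generation. Each $a\in A_1\times\dots\times A_m$ is a point of this piece. It lies in $c+G_i'$, where $c=(a_1,\dots,a_{i-1},0,\dots,0)$. Set $u_a=f(a)$ and $w=f(P_i^-(c))$. The two estimates (45), together with (46), give
$$\Big|d(w,u_a)-\sigma\big(h_i^k(a)-h_i^k(P_i^-(c))\big)\Big|\le\big(\eta+C2^{-\ell/\eta}\big)r_k.$$
By (36), the difference of the two values of $h_i^k$ is $r_k\big(\alpha_i(H_i+a_i)+\varepsilon\,t_k(a_i)\big)$. So (41) holds when $\eta$ is small, and $(k,f(0))$ is bad. The tree with this single node has size 1 and score 1, although the piece is $1/6$-generic. This contradiction shows that $f$ does not exist. Together with Lemma 40, it proves Theorem 4.

&nbsp;
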